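\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hM}{\widehat{M}}
\newcommand{\hV}{\widehat{V}}
\newcommand{\oD}{\overline{D}}
\newcommand{\Sm}{\mathcal{S}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\GG}{\mathsf{G}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\df}{def}

\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Claim}[equation]{Claim}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\theoremstyle{remark}
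\newtheorem{Remark}[equation]{Remark}
\newtheorem{Example}[equation]{Example}

\title{A Margulis lemma for super Ricci flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the generalized Margulis lemma for arbitrary super Ricci flows on closed manifolds.
If an $n$-dimensional super Ricci flow has existed for time $T$, then the loops of length at most $\eps(n)\sqrt{T}$ at any point generate a group that has a generating set of size at most $C(n)$ and a nilpotent subgroup of index at most $C(n)$.
Nothing is assumed about the curvature, the volume or the speed at which the metric expands.
In this generality the volume comparison behind the known proofs for lower Ricci curvature bounds is not available.
We replace it by a concentration estimate for the lengths of loops, which comes from the heat flow of $1$-forms and is uniform over all scales.
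\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Introduction}
A smooth family of Riemannian metrics $(g_t)_{t\in I}$ is called a super Ricci flow if
\[ \partial_t g_t + 2\Ric_{g_t} \geq 0 . \]
Bamler \cite{Bam23} proved that the super Ricci flows of a given dimension form a precompact class.
This is the parabolic counterpart of Gromov's precompactness theorem, and like that theorem it allows the flows to collapse.
It leads to the question of what happens to the topology of a flow that collapses.

For a lower Ricci curvature bound, the basic answer is the generalized Margulis lemma, which was conjectured by Gromov and proved by Kapovitch and Wilking \cite{KW}: short loops generate a virtually nilpotent group.
We show that this holds in the whole class considered by Bamler.

\begin{Theorem}\label{Thm_main}
For every $n$ there are constants $\eps(n)>0$ and $C(n)<\infty$ with the following property.
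Let $(g_t)_{t\in[-T,0]}$ be a super Ricci flow on a closed, connected $n$-manifold $M$ and let $x\in M$.
Let $\Gamma\subset\pi_1(M,x)$ be a subgroup generated by loops of $g_0$-length at most $\eps(n)\sqrt T$. Then:
\begin{enumerate}[label=(\alph*)]
\item $\Gamma$ can be generated by $C(n)$ elements.
\item $\Gamma$ has a nilpotent subgroup of index at most $C(n)$.
\end{enumerate}
\end{Theorem}

So a complicated fundamental group forces every super Ricci flow to expand at the parabolic rate.

\begin{Corollary}\label{Cor_global}
Let $M$ be a closed, connected $n$-manifold.
\begin{enumerate}[label=(\alph*)]
\item If $\pi_1(M)$ has no nilpotent subgroup of index at most $C(n)$, then every super Ricci flow $(g_t)_{t\in[0,T]}$ on $M$ satisfies $\diam(M,g_t)\geq\frac12\eps(n)\sqrt t$.
\item If $M$ carries an ancient super Ricci flow, or one whose diameter tends to $0$ at its final time, then $\pi_1(M)$ has a nilpotent subgroup of index at most $C(n)$.
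\item If $\pi_1(M)$ is a torsion-free, non-elementary hyperbolic group and $(g_t)_{t\in[0,T]}$ is a super Ricci flow on $M$, then at each time $t$ there is a point at which all non-contractible loops have length at least $\eps(n)\sqrt t$.
\end{enumerate}
\end{Corollary}

\begin{Example}
In Corollary~\ref{Cor_global}(b), ``nilpotent'' cannot be replaced by ``abelian''.
On a compact quotient of the Heisenberg group, the family $A(t)(dx^2+dy^2)+B(t)(dz-x\,dy)^2$ is a super Ricci flow if and only if $A'\geq B/A$ and $B'\geq -B^2/A^2$.
This holds for all $t\in\IR$ if $A=1+e^t$ and $B=e^t$.
\end{Example}

\begin{Remark}
Suppose that $\Ric_g+\mathcal L_Xg\geq-\lambda g$ for some $\lambda>0$ and some vector field $X$, and let $\phi_t$ be the flow of $2(1+2\lambda t)^{-1}X$.
Then $(1+2\lambda t)\phi_t^*g$ is a super Ricci flow, so Theorem~\ref{Thm_main} applies to $g$ with $T=1/(4\lambda)$.
For $X=0$ we recover the generator and index bounds of \cite{KW} for subgroups of the fundamental group of a closed manifold, without using Cheeger--Colding theory.
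We do not recover two further features of \cite{KW}: the version for the fundamental group of a ball, and the bound $n$ on the length of a nilpotent basis.
\end{Remark}

\subsection{History}
Margulis' lemma for bounded sectional curvature was extended to lower sectional curvature bounds by Fukaya and Yamaguchi \cite{FY}.
The uniform index bound in that setting is due to Kapovitch, Petrunin and Tuschmann \cite{KPT}.
The theorem of Kapovitch and Wilking \cite{KW} is the closest predecessor of Theorem~\ref{Thm_main}.
Breuillard, Green and Tao \cite{BGT} derived virtual nilpotency from a packing bound, by means of their classification of approximate groups.
Jaramillo \cite{Jar} extended parts of the theory to Bakry--\'Emery curvature bounds with a bounded potential.

Super Ricci flows were characterized by McCann and Topping \cite{MT} through the contraction of Wasserstein distances.
The heat kernel estimates that we use are due to Hein and Naber \cite{HN} and Bamler \cite{Bam20,Bam23}; see \cite{CK} for related information-theoretic estimates.
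Ilmanen and Knopf \cite{IK} bounded the lengths of homologically essential loops from below along a Ricci flow.
Yokota \cite{Yok} and Bamler \cite{Bam21} showed that ancient flows that are non-collapsed in a suitable sense have finite fundamental group.
To our knowledge, no Margulis lemma was known for general super Ricci flows.

The proofs in \cite{KW,BGT} rest on a doubling property.
For super Ricci flows, the known packing estimates only compare a large ball at one time with small balls at an \emph{earlier} time.
In between, the metric may expand by an arbitrary factor; for instance $e^{\Lambda t}g$ is a super Ricci flow for every flat metric $g$ and every $\Lambda>0$.
Hence these estimates do not produce approximate groups.
Moreover, a rapidly expanding direction disappears from the limits constructed in \cite{Bam23}, together with the part of the group that acts along it.

\subsection{Overview}
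Section~\ref{sec_prelim} collects consequences of Bamler's estimates for the displacement functions of deck transformations.

Section~\ref{sec_transport} contains the main new estimate.
The heat flow of $1$-forms transports tangent vectors backward in time without increasing their length.
If we pass to the quotient by an abelian group $A$, then some additional length is lost.
We show that the total loss controls how the lengths of the elements of $A$ vary from point to point, however short these elements are.
An orthonormal frame can lose a total squared length of at most $n$.
It follows that at most times the shortest elements of $A$ have comparable lengths on most of a macroscopic region, with constants that do not depend on the ratio of the scales.

In Section~\ref{sec_descent} we deduce that if $A$ is normal, or normal in an approximate sense, then it contains a non-trivial element with boundedly many conjugates.
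Otherwise we could produce arbitrarily short loops within a compact time interval.

The rest of the proof finds such a subgroup.
Following \cite{KW}, we argue by downward induction on the number of almost splitting directions of the quotient.
In Section~\ref{sec_split} we find a point and a scale at which the very short elements preserve one more direction than the whole group does.
In Section~\ref{sec_proof} we apply the induction hypothesis to these elements.
We conclude with a theorem of Duguid and McLain \cite{DM,McL}, by which a finitely generated group is virtually nilpotent if each of its non-trivial quotients has a non-trivial finite conjugacy class.
This criterion plays a similar role in \cite{FHTV}.

\section{Preliminaries}\label{sec_prelim}
\subsection{Heat kernels on covering spaces}
Throughout, $(g_t)$ is a super Ricci flow over a compact time interval on a closed, connected $n$-manifold $M$.
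We lift it to a connected covering $\hM\to M$, and $\Gamma$ denotes a group of deck transformations.
All constants may depend on $n$.

The lifted flow has bounded geometry.
So bounded solutions of heat equations are unique, the maximum principle holds for functions of polynomial growth, and the heat kernel $K(y,t;w,s)$ and its derivatives satisfy Gaussian bounds.
We use this only qualitatively, for example to differentiate under integrals and to integrate by parts.
We write $\square=\partial_t-\triangle$ and
\[ d\nu_{y,t;s}=K(y,t;\cdot,s)\,dg_s,\qquad P_{t,s}f(y)=\int f\,d\nu_{y,t;s}. \]
Then $\gamma_*\nu_{y,t;s}=\nu_{\gamma y,t;s}$ and $\frac{d}{ds}\int h\,d\nu_{y,t;s}=\int\square h\,d\nu_{y,t;s}$.
Let $\Phi(a)=(4\pi)^{-1/2}\int_{-\infty}^ae^{-r^2/4}dr$ and $H=\frac{(n-1)\pi^2}2+4$.
For $s<t$ we have:
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} There is a point $z$, called a \emph{center} of $\nu_{y,t;s}$, with $\int d_s^2(z,\cdot)\,d\nu_{y,t;s}\leq H(t-s)$.
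\item\label{P2} The Wasserstein distance $d_{W_1}^{g_s}(\nu_{y,t;s},\nu_{y',t;s})$ is non-decreasing in $s$ and at most $d_t(y,y')$.
\item\label{P3} For a Borel set $B$, the function $y\mapsto\nu_{y,t;s}(B)$ is constant or of the form $\Phi\circ f$, where $f$ is $(t-s)^{-1/2}$-Lipschitz. In particular, it is $(t-s)^{-1/2}$-Lipschitz itself.
\item\label{P4} For every $\eps>0$ there is a $c(\eps)>0$ such that $\nu_{y,t;s}\big(\overline B_s(w,\eps\sqrt{t-s})\big)\geq c(\eps)$ for all $w$ outside a set of $\nu_{y,t;s}$-measure at most $\eps$.
\end{enumerate}
Properties \ref{P1}--\ref{P3} are Proposition~3.12, Lemma~2.7 and Theorem~4.1 of \cite{Bam20}.
They are stated there for closed manifolds.
Their proofs combine local computations with the maximum principle and therefore apply to $\hM$.Property \ref{P4} is the mass distribution bound \cite[Proposition~4.1]{Bam23}, which holds for every $H$-concentrated metric flow.

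A \emph{heat flow} will be a smooth map $u=(u_1,\ldots,u_k)$ with $\square u=0$ that is bounded together with all its derivatives.
Its Gram matrix is $\GG=(\langle\nabla u_a,\nabla u_b\rangle)_{a,b}$.
By Bochner's formula, $-\square\GG$ is non-negative definite and $|\nabla P_{t,s}f|\leq P_{t,s}|\nabla f|$.
Writing $\Var$ for the variance of a function, we obtain
\begin{equation}\label{eq_Poincare}
\begin{split}
2(t-s)|\nabla P_{t,s}f|^2(y)\leq\Var_{\nu_{y,t;s}}(f)&=2\int_s^t\!\!\int|\nabla P_{t',s}f|^2d\nu_{y,t;t'}\,dt'\\
&\leq2(t-s)P_{t,s}|\nabla f|^2(y).
\end{split}
\end{equation}

\subsection{Displacement functions}
For $\gamma\in\Gamma$ and $\tau\geq0$ set
\[ |\gamma|(y,t):=d_t(y,\gamma y),\qquad \ell_\gamma(y,t;\tau):=d_{W_1}^{g_{t-\tau}}(\nu_{y,t;t-\tau},\nu_{\gamma y,t;t-\tau}). \]
Both quantities are subadditive in $\gamma$ and invariant under $\gamma\mapsto\gamma^{-1}$.
By \ref{P2}, $\ell_\gamma$ is non-increasing in $\tau$ and $\ell_\gamma\leq|\gamma|$.
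Since $M$ and the time interval are compact,
\begin{equation}\label{eq_discrete}
\inf\big\{|\gamma|(y,t)\;:\;\gamma\neq1,\ (y,t)\text{ arbitrary}\big\}>0.
\end{equation}

\begin{Lemma}\label{Lem_persist}
Let $s<t$ and $a\geq1$.
There is a set of $\nu_{y,t;s}$-measure at least $1-a^{-2}$ on which
$|\gamma|(\cdot,s)\leq\ell_\gamma(y,t;t-s)+4a\sqrt{H(t-s)}$ for all $\gamma\in\Gamma$.
\end{Lemma}

\begin{proof}
A center $z$ satisfies $|\gamma|(z,s)\leq\ell_\gamma(y,t;t-s)+2\sqrt{H(t-s)}$.
Take the ball of radius $a\sqrt{H(t-s)}$ around $z$.
\end{proof}

\begin{Lemma}\label{Lem_ac}
For all $R<\infty$ and $c\in(0,1)$ there is a $c'>0$ with the following property.
Let $\mu,\mu'$ be probability measures such that $\int d_t(z,\cdot)\,d\mu$ and $\int d_t(z,\cdot)\,d\mu'$ are at most $R\sqrt{t-s}$ for some $z$.
If $\int\nu_{y,t;s}(B)\,d\mu(y)\geq c$, then $\int\nu_{y,t;s}(B)\,d\mu'(y)\geq c'$.
\end{Lemma}

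\begin{proof}
We may assume that $t-s=1$.
The integrand is at least $c/2$ on a set of $\mu$-measure at least $c/2$, and this set meets $B_t(z,4R/c)$.
By \ref{P3}, the integrand is at least $\Phi(\Phi^{-1}(c/2)-4R/c-2R)$ on $B_t(z,2R)$.
This ball has $\mu'$-measure at least $\frac12$.
\end{proof}

\begin{Lemma}[Packing]\label{Lem_packing}
For all $R,\eps>0$ there is a $K<\infty$ with the following property.
Let $\tau=t-s>0$ and let $X\subset\Gamma$ be a subset with $\ell_\gamma(y,t;\tau/2)\leq R\sqrt\tau$ for all $\gamma\in X$.
Then there are a set $E$ with $\nu_{y,t;s}(E)\geq1-\eps$ and a partition of $X$ into at most $K$ classes such that $|\gamma^{-1}\gamma'|(\cdot,s)\leq\eps\sqrt\tau$ on $E$ whenever $\gamma,\gamma'$ lie in the same class.
\end{Lemma}

\begin{proof}
Assume that $\tau=1$ and let $E_c:=\{w:\nu_{y,t;s}(\overline B_s(w,\eps/8))\geq c\}$.
This set has an $\eps/4$-net with at most $1/c$ points.
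By \ref{P4} we can fix $c$ such that $E:=E_c$ has measure at least $1-\eps$.
Lemma~\ref{Lem_ac}, applied to $\nu_{y,t;t-1/2}$ and $\nu_{\gamma^{-1}y,t;t-1/2}$, gives $\gamma E\subset E_{c'}$ for all $\gamma\in X$.
For each $\gamma\in X$ and each net point $w$ of $E$, choose a net point of $E_{c'}$ within distance $\eps/4$ of $\gamma w$.
Partition $X$ according to the resulting map between the two nets.
If $\gamma,\gamma'$ induce the same map, then $d_s(\gamma w,\gamma'w)$ is at most $\eps/2$ on the net and at most $\eps$ on $E$.
\end{proof}

\subsection{Small elements}\label{subsec_small}
We will often work in the following \emph{pointed setting}.
The flow is defined at least on $[-4T,0]$ for some $T\geq100$, a point $x\in\hM$ is fixed, and
\[ \nu_s:=\nu_{x,0;s},\qquad S:=\{\gamma\in\Gamma\;:\;|\gamma|(x,0)\leq1\}. \]
We write $S^K$ for the set of products of $K$ elements of $S$.

\begin{Definition}[Small elements]
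For $s\in[-T,-1]$ and $\eta\in(0,\frac12)$ let
\[ \Sm_s(\eta):=\big\{\gamma\in\Gamma\;:\;\nu_s\big(|\gamma|(\cdot,s)>\eta\big)\leq\eta\big\}. \]
\end{Definition}

These sets are finite and symmetric, and $\Sm_s(\eta)\Sm_s(\eta')\subset\Sm_s(\eta+\eta')$.

\begin{Lemma}\label{Lem_small}
Given $T,K,\eta'$, the following holds for all sufficiently small $\eta$ and all times $-T\leq s\leq t\leq-1$.
\begin{enumerate}[label=(\alph*)]
\item\label{small_a} There is a set of $\nu_s$-measure at least $1-\eta'$ on which $|\gamma|(\cdot,s)\leq\eta'$ for all $\gamma\in\Sm_s(\eta)$.
\item\label{small_b} If $t-s\leq\eta$, then $\Sm_t(\eta)\subset\Sm_s(\eta')$.
\item\label{small_c} If $\gamma\in S^K\cup\Sm_t(\eta)$, then $\gamma\Sm_s(\eta)\gamma^{-1}\subset\Sm_s(\eta')$.
\item\label{small_d} Every $\gamma\in\Sm_t(\eta)$ has a positive power that lies in $\Sm_s(\eta')$.
\end{enumerate}
\end{Lemma}

\begin{proof}
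If $\nu_s(\overline B_s(w,\eta'/4))>\eta$, then $|\gamma|(w,s)\leq\eta+\eta'/2$ for all $\gamma\in\Sm_s(\eta)$.
So Assertion~\ref{small_a} follows from \ref{P4}.
Assertion~\ref{small_b} follows from Lemma~\ref{Lem_persist} with $a=\eta^{-1/4}$.

For Assertion~\ref{small_c}, note that $\{|\gamma\gamma'\gamma^{-1}|>\eta\}=\gamma B$, where $B=\{|\gamma'|>\eta\}$ has $\nu_s$-measure at most $\eta$.
If $\gamma\in S^K$, then $\nu_s(\gamma B)\leq\Phi(\Phi^{-1}(\eta)+K)$ by \ref{P3}.
If $\gamma\in\Sm_t(\eta)$ and $t-s>\eta$, then \ref{P3} gives
\[ \nu_s(\gamma B)=\int\nu_{\gamma^{-1}y,t;s}(B)\,d\nu_t(y)\leq\nu_s(B)+\eta+\sqrt\eta. \]
If $t-s\leq\eta$, then we use Assertion~\ref{small_b} and multiply three small elements.

In Assertion~\ref{small_d} we may assume, by Assertion~\ref{small_b}, that $t-s\geq\tau_0(\eta')>0$.
Choose $y$ within distance $2\sqrt{HT}$ of a center of $\nu_t$ such that $|\gamma|(y,t)\leq\eta$.
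By Lemma~\ref{Lem_ac} there is an $\eps(T,\eta')\in(0,\eta'/\sqrt T)$ such that $\nu_{y,t;s}(B)\leq\eps$ implies $\nu_s(B)\leq\eta'$.
Let $K'$ be the constant from Lemma~\ref{Lem_packing} for $R=1$ and this $\eps$.
If $K'\eta\leq\sqrt{\tau_0}$, then that lemma applies to $1,\gamma,\ldots,\gamma^{K'}$, and two of these powers lie in the same class.
\end{proof}

\section{Concentration of displacement functions}\label{sec_transport}
In this section we work in the pointed setting and fix an \emph{abelian} subgroup $A\subset\Gamma$.
We study how the lengths of the elements of $A$ depend on the point.

\subsection{Transport of tangent vectors}
Let $\mathbf P_{t,s}\alpha$ be the bounded solution of $\partial_t\alpha=-(dd^*+d^*d)\alpha$ that starts from a $1$-form $\alpha$ at time $s$.
Then $dP_{t,s}f=\mathbf P_{t,s}df$.
Solutions satisfy
\[ \square|\alpha|^2=-2|\nabla\alpha|^2-(\partial_tg+2\Ric)(\alpha,\alpha), \]
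so $|\mathbf P_{t,s}\alpha|\leq P_{t,s}|\alpha|$ by Kato's inequality.
Dividing the kernel of $\mathbf P$ by $K$, we obtain for each $v\in T_y\hM$ a smooth vector field $\hV_v=\hV_{v,t;s}$, linear in $v$, such that
\begin{equation}\label{eq_V}
(\mathbf P_{t,s}\alpha)(v)=\int\alpha(\hV_v)\,d\nu_{y,t;s},\qquad|\hV_v|_{g_s}\leq|v|_{g_t}\quad\text{everywhere}.
\end{equation}
Taking $\alpha=df$ shows that the derivative of $K$ in its first variable is $\partial_vK=-\dv(K\hV_v)$.

Let $V_v=V_{v,t;s}$ be the orthogonal projection of $\hV_v$ in $L^2(\nu_{y,t;s})$ onto the $A$-invariant vector fields.
It is obtained by averaging over $A$-orbits with weights proportional to $K$.
For $A$-invariant $\alpha$, (\ref{eq_V}) remains true with $V_v$ in place of $\hV_v$.
Conditional expectations of this kind were studied by Elworthy and Yor \cite{EY}.

\begin{Definition}[Defect]
For $v\in T_y\hM$ set
\[ Q_{t,s}(v):=\int|V_{v,t;s}|^2\,d\nu_{y,t;s},\qquad\df_{t,\tau}(v):=|v|_{g_t}^2-Q_{t,t-\tau}(v)\geq0. \]
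\end{Definition}

\begin{Lemma}\label{Lem_defect}
For $s<t$ and $\tau>0$ we have
\begin{align}
\int|\hV_{v,t;s}-V_{v,t;s}|^2\,d\nu_{y,t;s}&\leq\df_{t,t-s}(v),\label{eq_def1}\\
\int\df_{s,\tau}(V_{v,t;s})\,d\nu_{y,t;s}&\leq Q_{t,s}(v)-Q_{t,s-\tau}(v).\label{eq_def2}
\end{align}
In particular, $Q_{t,s}$ is non-decreasing in $s$ and $\df_{t,\tau}$ is non-decreasing in $\tau$.
\end{Lemma}

\begin{proof}
The first bound is Pythagoras' theorem.
For the second one, let $\alpha$ be the $1$-form dual to $V_{v,t;s-\tau}$.
It is bounded and $A$-invariant, and $P_{t,s-\tau}|\alpha|^2(y)=Q_{t,s-\tau}(v)$. Hence
\begin{align*}
Q_{t,s-\tau}(v)&=\int(\mathbf P_{s,s-\tau}\alpha)(V_{v,t;s})\,d\nu_{y,t;s}
\leq\int Q_{s,s-\tau}(V_{v,t;s})^{1/2}\big(P_{s,s-\tau}|\alpha|^2\big)^{1/2}d\nu_{y,t;s}\\
&\leq\Big(\int Q_{s,s-\tau}(V_{v,t;s})\,d\nu_{y,t;s}\Big)^{1/2}Q_{t,s-\tau}(v)^{1/2},
\end{align*}
which implies (\ref{eq_def2}).
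\end{proof}

\subsection{A regularized displacement function}
For $\gamma\in\Gamma$ write $\rho=K(y,s;\cdot,s-\tau)$ and $\rho'=K(\gamma y,s;\cdot,s-\tau)$, and consider the Le Cam divergence and its average,
\[ D_\gamma(y,s;\tau):=\frac12\int\frac{(\rho-\rho')^2}{\rho+\rho'}\,dg_{s-\tau}\in[0,1],\qquad
\oD_\gamma(y,s;\delta):=\frac1\delta\int_\delta^{2\delta}D_\gamma(y,s;\tau)\,d\tau. \]
Note that $\oD_{\beta\gamma\beta^{-1}}(\beta y,s;\delta)=\oD_\gamma(y,s;\delta)$ for $\beta\in\Gamma$.
So for $b\in A$ the function $\oD_b(\cdot,s;\delta)$ is $A$-invariant.
This is where we need $A$ to be abelian.

The first two assertions below say that $\oD_\gamma$ detects whether $\gamma$ has length $\lesssim\sqrt\delta$.
The third one is the key estimate.

\begin{Lemma}\label{Lem_D}
There is a $\Lambda=\Lambda(n)\geq2$ such that:
\begin{enumerate}[label=(\alph*)]
\item\label{D_a} $\oD_\gamma(y,s;\delta)\leq|\gamma|(y,s)/\sqrt\delta$.
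\item\label{D_b} Suppose that $\oD_\gamma(y,s;\delta)<\frac34$ and let $z$ be a center of $\nu_{y,s;s-2\delta}$. Then
\[ |\gamma|(z,s-2\delta)\leq10\sqrt{2H\delta},\qquad\ell_\gamma(y,s;2\delta)\leq12\sqrt{2H\delta}, \]
and $\oD_\gamma(y,s;\delta')\leq\frac12$ for all $\delta'\geq\Lambda\delta$.
\item\label{D_c} For $b\in A$ and $v\in T_y\hM$ we have $|\partial_v\oD_b(y,s;\delta)|^2\leq4\delta^{-1}\df_{s,2\delta}(v)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $p=\rho/(\rho+\rho')$.
The integrand of $D_\gamma$ is homogeneous of degree $1$ in $(\rho,\rho')$, with partial derivatives $\frac12-2(1-p)^2$ and $\frac12-2p^2$.
Both $\rho$ and $\rho'$ solve the conjugate heat equation.
By homogeneity, its zeroth order term cancels against the derivative of the volume form.
Moreover $\partial_v\rho=-\dv(\rho\hV)$ and $\partial_v\rho'=-\dv(\rho'\gamma_*\hV)$, where $\hV=\hV_{v,s;s-\tau}$.
Integration by parts gives
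\begin{align*}
\partial_\tau D_\gamma&=-4\int|\nabla p|^2(\rho+\rho')\,dg_{s-\tau},\\
\partial_vD_\gamma&=4\int p(1-p)\langle\nabla p,\hV-\gamma_*\hV\rangle(\rho+\rho')\,dg_{s-\tau}.
\end{align*}
Let $\gamma=b\in A$ and $V=V_{v,s;s-\tau}$.
Then $\hV-b_*\hV=(\hV-V)-b_*(\hV-V)$.
Since $4p^2(1-p)^2(\rho+\rho')\leq\min\{\rho,\rho'\}$, the Cauchy--Schwarz inequality and (\ref{eq_def1}) yield
\[ |\partial_vD_b|^2\leq-\partial_\tau D_b\int|\hV-b_*\hV|^2\min\{\rho,\rho'\}\,dg_{s-\tau}\leq-4\,\partial_\tau D_b\cdot\df_{s,\tau}(v). \]
Averaging over $\tau\in[\delta,2\delta]$ proves Assertion~\ref{D_c}.

We have $D_\gamma\leq\frac12\int|\rho-\rho'|$.
So by \ref{P3},
\[ D_\gamma(y,s;\tau')\leq\ell_\gamma(y,s;\tau)/\sqrt{\tau'-\tau}\qquad\text{for }0\leq\tau<\tau'. \]
This gives Assertion~\ref{D_a} and reduces Assertion~\ref{D_b} to its first inequality.
Since $D_\gamma$ is non-increasing in $\tau$, for $\tau=2\delta$ we have $2\int\min\{\rho,\rho'\}\geq1-D_\gamma>\frac14$.
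Let $B$ be the ball of radius $5\sqrt{2H\delta}$ around $z$.
If $B$ and $\gamma B$ were disjoint, then \ref{P1} would give $\int\min\{\rho,\rho'\}\leq\frac2{25}$, a contradiction.
\end{proof}

By Assertion~\ref{D_b}, for fixed $s,\delta$ and locally in $y$, only finitely many $\gamma$ satisfy $\oD_\gamma<\frac34$.

\subsection{Quiet times}
From now on let $\eps_*:=10^{-6}/H$.
For a bounded, $A$-invariant Lipschitz function $f$ at time $s<0$ define
\[ e_f(y,t):=\sum_{i=1}^n\int|df(V_{v_i,t;s})|^2\,d\nu_{y,t;s},\qquad\EE_s(f):=\int_s^0\!\!\int e_f(\cdot,t)\,d\nu_t\,dt, \]
where $v_1,\ldots,v_n$ is a $g_t$-orthonormal basis at $y$.

\begin{Lemma}\label{Lem_quiet}
There are a constant $\lambda(n)$ and a measurable set of times in $[-T,0)$, called \textbf{quiet}, whose complement has measure at most $\eps_*T$, such that the following holds.
Let $s$ be quiet and $0<\delta\leq T$.
If $f_1,f_2,\ldots$ are functions as above and $\sum_j|df_j(v)|^2\leq\kappa\delta^{-1}\df_{s,2\delta}(v)$ for all vectors $v$ at almost every point, then $\sum_j\EE_s(f_j)\leq\lambda\kappa$.
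\end{Lemma}

\begin{proof}
Set $q(t,s):=\int\tr Q_{t,s}\,d\nu_t$ for $s<t$ and $q(t,s):=n$ for $s\geq t$.
Then $q\in[0,n]$ is non-decreasing in $s$, and so is $\Psi(s):=\int_{-3T}^0q(t,s)\,dt\in[0,3nT]$.
By (\ref{eq_def2}),
\[ \sum_j\EE_s(f_j)\leq\frac\kappa\delta\int_s^0\big(q(t,s)-q(t,s-2\delta)\big)\,dt\leq\kappa\,\frac{\Psi(s)-\Psi(s-2\delta)}\delta. \]
Call $s$ quiet if the last quotient is at most $\lambda$ for all $\delta\leq T$.
By the Hardy--Littlewood maximal inequality for the measure $d\Psi$, the remaining times have measure at most $CnT/\lambda$.
\end{proof}

The set of quiet times depends on $A$, but not on $\delta$ or on any particular element of $A$.
We draw two conclusions.
Both use the semigroup proofs of the Poincar\'e and logarithmic Sobolev inequalities, with the damping of the gradient retained as in \cite{CHL}.

\begin{Proposition}[Concentration of the scale]\label{Prop_scale}
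For every $a\in(0,\frac12]$ there is a $C_a<\infty$ with the following property.
Let $s$ be quiet, let $\emptyset\neq X\subset A$ and set $m_\delta:=\inf_{b\in X}\oD_b(\cdot,s;\delta)$.
If $\nu_s(m_\delta\leq\frac12)\geq a$, then $\nu_s(m_{\delta'}\leq\frac12)\geq1-a$ whenever $C_a\delta\leq\delta'\leq T$.
\end{Proposition}

\begin{proof}
Suppose first that $\delta\leq T$ and that both $\{m_\delta\leq\frac12\}$ and $\{m_\delta\geq\frac34\}$ have $\nu_s$-measure at least $a$.
We claim that $Z:=\{\frac12<m_\delta<\frac34\}$ has measure at least $c(a)>0$.

Let $f:=\min\{1,(3-4m_\delta)_+\}$.
Then $\Var_{\nu_s}(f)\geq a^2$, and $\EE_s(f)\leq64\lambda$ by Lemmas~\ref{Lem_D}\ref{D_c} and \ref{Lem_quiet}.
Set $u:=P_{t,s}f$ and $w:=P_{t,s}\chi_Z$.
Since $df=0$ almost everywhere outside $Z$, (\ref{eq_V}) implies $|\nabla u|^2\leq w\,e_f$.
Since $0\leq u\leq1$, we also have
\[ \square(w^2u^2+8w^2)\leq-2w^2|\nabla u|^2+8w|\nabla u||\nabla w|-16|\nabla w|^2\leq-w^2|\nabla u|^2, \]
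so $\int_s^0\int w^2|\nabla u|^2d\nu_t\,dt\leq9\nu_s(Z)$.
Splitting the integral in (\ref{eq_Poincare}) according to whether $w\leq\zeta$ or $w>\zeta$, we get
\[ a^2\leq128\lambda\zeta+18\zeta^{-2}\nu_s(Z). \]
The claim follows by taking $\zeta=a^2/(256\lambda)$.

Now apply the claim at the scales $\delta_j=\Lambda^j\delta$.
By Lemma~\ref{Lem_D}\ref{D_b}, we have $\{m_{\delta_j}<\frac34\}\subset\{m_{\delta'}\leq\frac12\}$ for all $\delta'\geq\delta_{j+1}$.
So the measure of $\{m_{\delta_j}\leq\frac12\}$ increases by at least $c(a)$ in each step, for as long as $\nu_s(m_{\delta_j}\geq\frac34)\geq a$.
This can last for at most $1/c(a)$ steps, which proves the proposition.
\end{proof}

\begin{Proposition}[Concentration of the element]\label{Prop_atom}
For every $K$ there is a $c>0$ with the following property.
Let $s$ be quiet and $\delta\leq T$, and abbreviate $\oD_b=\oD_b(\cdot,s;\delta)$.
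Suppose that at each point of a set of $\nu_s$-measure at least $\frac14$, some $b\in A\setminus\{1\}$ satisfies $\oD_b\leq\frac12$, while fewer than $K$ elements $b\in A\setminus\{1\}$ satisfy $\oD_b<\frac34$.
Then there is a single $b\in A\setminus\{1\}$ with $\nu_s(\oD_b<\frac34)\geq c$.
\end{Proposition}

\begin{proof}
For $b\in A\setminus\{1\}$ let $h_b:=(\frac34-\oD_b)_+$.
Let $h_*$ be the $K$-th largest of these numbers, or $0$ if there are fewer than $K$, and set $f_b:=(h_b-h_*)_+$.
At every point fewer than $K$ of the $f_b$ are non-zero.
So $\sum_b\EE_s(f_b)\leq16K\lambda$ by Lemmas~\ref{Lem_D}\ref{D_c} and \ref{Lem_quiet}.
By assumption, the numbers $p_b:=\int f_b^2\,d\nu_s\in[0,1)$ satisfy $\sum_bp_b\geq\frac1{64}$.

Suppose that $p_b>0$ and let $u:=P_{t,s}f_b^2$.
By (\ref{eq_V}) we have $-\square(u\log u)=|\nabla u|^2/u\leq4e_{f_b}$.
Integration against $d\nu_t\,dt$ gives
\[ \int f_b^2\log f_b^2\,d\nu_s-p_b\log p_b\leq4\EE_s(f_b). \]
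Summing over $b$, we get $\sum_bp_b\log(1/p_b)\leq K+64K\lambda$.
Hence $p_b\geq c(K)$ for some $b$, and $\nu_s(\oD_b<\frac34)\geq p_b$.
\end{proof}

\section{Elements with few conjugates}\label{sec_descent}
In this section we turn the estimates of Section~\ref{sec_transport} into an algebraic statement.

\begin{Proposition}\label{Prop_descent}
For every $m\geq1$ there are constants $K<\infty$ and $T\geq100/\eps_*$, and for every $\eta\in(0,\frac12)$ a constant $\rho=\rho(m,\eta)\in(0,\eta)$, with the following property.
Consider the pointed setting for this $T$ and suppose that $S$ generates $\Gamma$.
Let $A\subset\Gamma$ be an abelian subgroup that satisfies one of the following conditions:
\begin{enumerate}[label=(\roman*)]
\item\label{desc_i} $A$ is normal and $A\cap\Sm_{s_0}(\frac14)\neq\{1\}$ for some $s_0\in[-\eps_*T,-1]$.
\item\label{desc_ii} There is a measurable set $J\subset[-T,-1]$ with $|J|\geq(1-\eps_*)T$ such that the following holds for all $s\in J$.
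We have $A\cap\Sm_s(\rho)\neq\{1\}$, and for every $b\in A\cap\Sm_s(\eta)$ the set $\{\gamma b\gamma^{-1}:\gamma\in S^K\}$ meets at most $m$ left cosets of $A$.
\end{enumerate}
Then some element of $A\setminus\{1\}$ has at most $K$ conjugates in $\Gamma$.
\end{Proposition}

\begin{proof}
We first choose the constants.
For $a\in(0,1)$ let $\zeta_a:=1/(100C_{a/2})$, where $C_{a/2}\geq1$ is taken from Proposition~\ref{Prop_scale}.
Let $K(a)$ be an integer that exceeds the number of classes in Lemma~\ref{Lem_packing} for $R=12\sqrt H$ and $\eps=\frac12\sqrt{\zeta_a}$.
Let $c\leq\frac12$ be the constant from Proposition~\ref{Prop_atom} for $K(\frac14)$.
Choose $K$ and then $T\geq100/\eps_*$ such that
\[ \frac{cK}{4m}\geq K(c/4),\qquad\frac K{\sqrt{\eps_*T}}\leq\frac c2. \]
Given $\eta$, choose $\tau_0\in(0,1)$ and then $\rho\in(0,\eta)$ such that
\[ 12\sqrt{H\tau_0}+4\sqrt{2H\tau_0/\eta}\leq\eta,\qquad4\rho^2\Lambda\,C_{\min\{c,\eta/2\}}\leq\tau_0/2. \]

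Suppose that every element of $A\setminus\{1\}$ has more than $K$ conjugates.
Let $J'$ be the set of quiet times $s\in[-T,-\eps_*T]$; in Case~\ref{desc_ii} we also require that $s,s-\tau_0\in J$.
Then $|J'|\geq(1-5\eps_*)T$.
We say that a time $s$ \emph{has scale $\delta$} if
\[ \nu_s\Big(\inf_{b\in A\setminus\{1\}}\oD_b(\cdot,s;\delta)\leq\tfrac12\Big)\geq\tfrac12. \]
Set $\overline\delta:=T/100$ in Case~\ref{desc_i} and $\overline\delta:=4\rho^2\leq T/100$ in Case~\ref{desc_ii}.

\begin{Claim}\label{Cl_descent}
Let $s,s'\in J'$.
If $s$ has scale $\delta\leq\overline\delta$ and $s-s'\geq4\delta$, then $s'$ has scale $(s-s')/100$.
\end{Claim}

\begin{proof}
Write $\oD_\gamma=\oD_\gamma(\cdot,s;\delta)$.
We first find $a\in\{\frac14,\frac c4\}$ and a set $Y$ with $\nu_s(Y)\geq a$ such that
\begin{equation}\label{eq_many}
\text{at each $y\in Y$, at least $K(a)$ elements $\gamma$ of one left coset of $A$ satisfy $\oD_\gamma<\tfrac34$.}
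\end{equation}
If this is impossible for $a=\frac14$, then Proposition~\ref{Prop_atom} provides an element $b\in A\setminus\{1\}$ with $\nu_s(\oD_b<\frac34)\geq c$.

The conjugates of $b$ by $S^K$ meet at most $m$ left cosets of $A$.
This is clear in Case~\ref{desc_i}.
In Case~\ref{desc_ii}, Lemma~\ref{Lem_D}\ref{D_b} and Proposition~\ref{Prop_scale} for $X=\{b\}$ show that $\oD_b(\cdot,s;\tau_0/2)\leq\frac12$ on a set of measure at least $1-\eta/2$.
On this set $\ell_b(\cdot,s;\tau_0)\leq12\sqrt{H\tau_0}$.
So $b\in\Sm_{s-\tau_0}(\eta)$ by Lemma~\ref{Lem_persist}, and the hypothesis applies.

The sets $\{\gamma b\gamma^{-1}:\gamma\in S^j\}$ grow strictly with $j$ until they fill the conjugacy class of $b$.
So for $j=K$ there are at least $K$ conjugates, and a number $K'\geq K/m$ of them lie in one coset.
By \ref{P3}, each of these conjugates $b'$ satisfies $\nu_s(\oD_{b'}<\frac34)\geq c-K/\sqrt{|s|}\geq c/2$.
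Hence on a set of measure at least $c/4$, at least $cK'/4$ of them satisfy $\oD_{b'}<\frac34$.
This proves (\ref{eq_many}) for $a=c/4$.

Let $y\in Y$ and $\tau:=s-s'$.
By Lemma~\ref{Lem_D}\ref{D_b}, the elements in (\ref{eq_many}) satisfy $\ell_\gamma(y,s;\tau/2)\leq12\sqrt{H\tau}$.
Two of them lie in the same class of Lemma~\ref{Lem_packing}.
So some $b''\in A\setminus\{1\}$ satisfies $|b''|(\cdot,s')\leq\frac12\sqrt{\zeta_a\tau}$ on a set of $\nu_{y,s;s'}$-measure at least $\frac12$.
Integrating over $Y$ and using Lemma~\ref{Lem_D}\ref{D_a}, we get
\[ \nu_{s'}\Big(\inf_{b\in A\setminus\{1\}}\oD_b(\cdot,s';\zeta_a\tau)\leq\tfrac12\Big)\geq\frac a2. \]
The claim now follows from Proposition~\ref{Prop_scale} at time $s'$.
\end{proof}

Choose $s_1\in J'$ with $s_1\geq-6\eps_*T$.
This time has scale $\delta_1:=\overline\delta$.
Indeed, in Case~\ref{desc_ii} every time in $J'$ has scale $\overline\delta$, by Lemma~\ref{Lem_D}\ref{D_a}.
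In Case~\ref{desc_i}, Lemma~\ref{Lem_persist} with $a=2$ gives an element $b\in A\setminus\{1\}$ with
\[ |b|(\cdot,s_1)\leq\tfrac14+8\sqrt{6H\eps_*T}\leq\tfrac12\sqrt{T/100} \]
on a set of measure at least $\frac9{16}$.

We now define $s_j\in J'$ and $\delta_j$ inductively.
Choose $s_{j+1}\in J'\cap[-T,s_j-4\delta_j]$ within distance $\delta_j$ of the supremum of this set, and let
\[ \delta_{j+1}:=\min\big\{(s_j-s_{j+1})/100,\ \overline\delta\big\}. \]
By Claim~\ref{Cl_descent} and the previous paragraph, $s_{j+1}$ has scale $\delta_{j+1}$.
We always have $\delta_1+\ldots+\delta_j\leq T/50$, so $J'\cap[s_j-4\delta_j,s_1]$ has measure at most $T/10$.
Hence the construction never stops, and $\delta_j\to0$.
By Lemma~\ref{Lem_D}\ref{D_b}, this contradicts (\ref{eq_discrete}).
\end{proof}

\section{Splitting directions}\label{sec_split}
In this section we set up the induction that proves Theorem~\ref{Thm_main}.

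\subsection{Split groups}
\begin{Definition}
A group $\Gamma$ of deck transformations of $\hM$ is \textbf{$(k,\eps)$-split} if there are a point $(y,t)$ and a scale $r>0$ such that the flow is defined on $[t-r^2/\eps,t]$ and:
\begin{enumerate}[label=(\arabic*)]
\item $\Gamma$ is generated by $\{\gamma\in\Gamma:|\gamma|(y,t)\leq r\}$.
\item There is a $\Gamma$-invariant heat flow $u:\hM\times[t-r^2/\eps,t]\to\IR^k$ with $\GG(y,t)=I$ and $P_{t,t-r^2/\eps}|\nabla u|^2(y)\leq k+\eps$.
\end{enumerate}
\end{Definition}

The second condition is empty for $k=0$ and cannot be satisfied for $k=n+1$.
If $\Gamma$ is $(k,\eps)$-split, then so is every quotient $\Gamma/\Gamma'$, acting on $\hM/\Gamma'$.

\begin{Lemma}\label{Lem_Gram}
Let $u$ be an $\IR^k$-valued heat flow with $\GG(y,t)=I$ and $P_{t,s'}|\nabla u|^2(y)\leq k+\eps$.
Then for all $s\in[s',t]$ and unit vectors $\xi\in\IR^k$ we have $P_{t,s}|\nabla(\xi\cdot u)|^2(y)\leq1+\eps$.
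Moreover, $\frac12I\leq\GG(\cdot,s)\leq2I$ outside a set of $\nu_{y,t;s}$-measure at most $C(n)\eps$.
\end{Lemma}

\begin{proof}
The matrix $P_{t,s}\GG(y)-I$ is non-negative definite and has trace at most $\eps$, which gives the first bound.
Since $P_{t,s}|\nabla(\xi\cdot u)|(y)\geq1$, it follows that $\int(|\nabla(\xi\cdot u)|-1)^2d\nu_{y,t;s}\leq\eps$.
Now use Chebyshev's inequality and polarization.
\end{proof}

We will often \emph{normalize} a heat flow $u$ at a point at which $\GG\geq cI$, by multiplying it by the constant matrix $\GG^{-1/2}$.
Since $-\square\GG\geq0$, this increases $-\square|\nabla u|^2$ by a factor of at most $1/c$.

\subsection{Gaining a direction}
For $\theta>0$ let $Z_s(\theta)$ be the set of points $y$ such that $\Gamma$ is generated by $\{\gamma:|\gamma|(y,s)\leq\theta\}$.

\begin{Proposition}\label{Prop_gain}
For all $T\geq100$ and $\theta,\eps'\in(0,1)$ there are $\sigma,\eps,\eta\in(0,\frac14)$ with the following property.
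Consider the pointed setting.
Suppose that $S$ generates $\Gamma$ and that there is a $\Gamma$-invariant heat flow $u:\hM\times[-T,0]\to\IR^k$ with
\begin{equation}\label{eq_split}
\GG(x,0)=I,\qquad\int|\nabla u|^2\,d\nu_{-T}\leq k+\eps.
\end{equation}
Let $s'\in[-T,-2]$ be a time with $\nu_{s'}(Z_{s'}(\theta))\leq\frac12$.
Then for all $s\in[s'+\sigma/2,s'+\sigma]$ outside a set of measure at most $\eps'\sigma$, every subgroup generated by a subset of $\Sm_s(\eta)$ is $(k+1,\eps')$-split.
\end{Proposition}

\begin{proof}
The constants $c_i$, $C$ and $\sigma$ will depend only on $n,T,\theta$.

\emph{Step 1: A function that is not $\Gamma$-invariant.}
By \ref{P4} there is a point $w\notin Z_{s'}(\theta)$ such that $B:=\overline B_{s'}(w,\theta/8)$ has $\nu_{s'}$-measure at least $c_1$.
Then
\[ O:=\big\langle\gamma\in\Gamma:|\gamma|(w,s')\leq\theta\big\rangle \]
is a proper subgroup of $\Gamma$, and it contains $\Sm_{s'}(\frac12\min\{\theta,c_1\})$.
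By Lemma~\ref{Lem_small}\ref{small_b}, if $\sigma$ and $\eta$ are small, then $O$ contains $\Sm_s(\eta)$ for all $s\in[s',s'+\sigma]$.

The function $f:=\min\{d_{s'}(\cdot,Ow),\theta\}$ is $O$-invariant and $1$-Lipschitz.
Pick $\gamma_0\in S\setminus O$.
Then $f\leq\theta/8$ on $B$ and $f\geq7\theta/8$ on $\gamma_0B$.
For $t>s'$ let $\overline f_{y,t}$ be the orthogonal projection of $f$ in $L^2(\nu_{y,t;s'})$ onto the $\Gamma$-invariant functions, and set
\[ h(y,t):=\int(f-\overline f_{y,t})^2\,d\nu_{y,t;s'}. \]
One of the sets $B_1:=B\cap\{\overline f_{x,0}\geq\theta/2\}$ and $B_2:=B\setminus B_1$ has measure at least $c_1/2$.
By \ref{P3}, the measure of $B_1\cup\gamma_0B_2$ is therefore bounded from below.
On this set $|f-\overline f_{x,0}|\geq3\theta/8$.
Hence $h(x,0)\geq c_2$.

\emph{Step 2: A new gradient at one point.}
By (\ref{eq_Poincare}) we have $h(\cdot,t)\leq2(t-s')$.
We now fix $\sigma$ as in Step~1 and such that $4\sigma\leq c_2/2$. Then
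\begin{equation}\label{eq_boxh}
\int_{s'+2\sigma}^0\int\square h\,d\nu_t\,dt\geq c_2/2.
\end{equation}
At a point $w'$ we have $\overline f_{y,t}=K_1/K_0$, where $K_0=\sum_\gamma K(y,t;\gamma w',s')$ and $K_1=\sum_\gamma K(y,t;\gamma w',s')f(\gamma w')$ solve the heat equation in $(y,t)$.
Since $h=P_{t,s'}f^2-\int_{\hM/\Gamma}K_1^2/K_0\,dg_{s'}$, it follows that
\[ \square h(y,t)=2\int|\nabla_y\overline f_{y,t}|^2\,d\nu_{y,t;s'}. \]
Let $\psi$ be bounded and $\Gamma$-invariant with $\int\psi^2d\nu_{y,t;s'}\leq1$, and set $\varphi:=(f-\overline f_{y,t})\psi$.
Then $\varphi$ is bounded and $O$-invariant.
In $L^2(\nu_{y,t;s'})$ it has norm at most $1$ and is orthogonal to all $\Gamma$-invariant functions.
For $v\in T_y\hM$, the identity $K_0\,\partial_v\overline f=\partial_vK_1-\overline f\,\partial_vK_0$ gives
\begin{equation}\label{eq_dual}
\int\psi\,\partial_v\overline f_{y,t}\,d\nu_{y,t;s'}=\partial_vP_{t,s'}\varphi.
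\end{equation}
So (\ref{eq_Poincare}) implies that $\square h\leq n/\sigma$ for $t\geq s'+2\sigma$.
By (\ref{eq_boxh}) we then have $\square h\geq c_3$ on a subset of $\hM\times[s'+2\sigma,0]$ of $d\nu_t\,dt$-measure at least $c_3$.

The function $P_{t,s'}|\nabla u|^2-|\nabla u|^2$ is non-negative and has $\nu_t$-average at most $\eps$.
By Lemma~\ref{Lem_Gram} and Markov's inequality, we can therefore find a point $(y_1,t_1)$ in this subset such that $y_1$ lies within distance $C$ of a center of $\nu_{t_1}$ and such that, after normalizing $u$,
\[ \GG(y_1,t_1)=I,\qquad P_{t_1,s'}|\nabla u|^2(y_1)\leq k+C\eps. \]
By (\ref{eq_dual}) we can choose $\psi$ such that the associated $\varphi$ satisfies $|\nabla P_{t_1,s'}\varphi|(y_1)\geq c_4$.
From now on we write $\varphi(\cdot,t)=P_{t,s'}\varphi$ and $\mu_s=\nu_{y_1,t_1;s}$.

Let $\tau=t_1-s'$.
For all $\beta\in\IR$, (\ref{eq_Poincare}) and orthogonality give
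\[ 2\tau\big(1+2\beta\langle\nabla u_a,\nabla\varphi\rangle(y_1,t_1)\big)\leq\Var_{\mu_{s'}}(u_a+\beta\varphi)\leq2\tau(1+C\eps)+\beta^2. \]
Hence $|\langle\nabla u_a,\nabla\varphi\rangle|(y_1,t_1)\leq C\sqrt\eps$.
So for small $\eps$ there is a unit vector $v$ at $(y_1,t_1)$ with $du(v)=0$ and $d\varphi(v)\geq c_4/2$.

\emph{Step 3: A new gradient at earlier times.}
Since $\int|\nabla\varphi|^2d\mu_s$ is non-increasing in $s$, (\ref{eq_Poincare}) bounds it by $2/\sigma$ for $s\geq s'+\sigma/4$.
Let $s\in[s'+\sigma/2,s'+\sigma]$ and consider the vector fields $\hV_{\cdot}=\hV_{\cdot,t_1;s}$.
For $v_a:=\nabla u_a(y_1,t_1)$, (\ref{eq_V}) gives $\int\langle\nabla u_a,\hV_{v_a}\rangle d\mu_s=1$ and $|\hV_{v_a}|\leq1$.
With Lemma~\ref{Lem_Gram} we obtain
\[ \int|\nabla u_a-\hV_{v_a}|^2d\mu_s\leq C\eps,\qquad\int\big(1-|\hV_{v_a}|^2\big)d\mu_s\leq C\eps. \]
At each point the quadratic form $v'\mapsto|v'|^2-|\hV_{v'}|^2$ is non-negative.
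As $v\perp v_a$, this implies $\langle\hV_{v_a},\hV_v\rangle^2\leq1-|\hV_{v_a}|^2$.
Thus
\[ \int|du(\hV_v)|^2d\mu_s\leq C\eps,\qquad\text{while}\qquad\int d\varphi(\hV_v)\,d\mu_s\geq c_4/2. \]
Using the $L^2$-bound on $\nabla\varphi$, we find for small $\eps$ a set $Y_s$ with $\mu_s(Y_s)\geq c_5$ on which
\[ d\varphi(\hV_v)\geq c_4/4,\qquad|\nabla\varphi|\leq C,\qquad|du(\hV_v)|\leq C\sqrt\eps,\qquad\GG\geq\tfrac12I. \]
On $Y_s$, the norm of $\nabla(\xi\cdot u+\beta\varphi)$ is at least $|\beta|c_4/4-C\sqrt\eps|\xi|$ and at least $|\xi|/2-C|\beta|$.
So for small $\eps$ the Gram matrix of the $O$-invariant map $U:=(u,\varphi)$ is at least $c_6I$ on $Y_s$.

\emph{Step 4: Choice of the point.}
Let $\tau'\leq\sigma/4$.
The function $F_s:=P_{s,s-\tau'}|\nabla U|^2-|\nabla U|^2$ is non-negative, and
\[ \int_{s'+\sigma/2}^{s'+\sigma}\int F_s\,d\mu_s\,ds\leq\tau'\int|\nabla U|^2d\mu_{s'+\sigma/4}\leq C\tau'. \]
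Fix $\tau'$ so small that $\mu_s(F_s>c_6\eps')\leq c_5/4$ for all $s$ outside a set of measure $\eps'\sigma$.
Let $r:=\sqrt{\eps'\tau'}$.
Since $t_1-s\geq\sigma$, Lemma~\ref{Lem_ac} shows that sets of small $\nu_s$-measure have small $\mu_s$-measure.
So by Lemma~\ref{Lem_small}\ref{small_a}, if $\eta$ is small, then outside a set of $\mu_s$-measure $c_5/4$ all $\gamma\in\Sm_s(\eta)$ satisfy $|\gamma|(\cdot,s)\leq r$.
Choose $y\in Y_s$ outside both exceptional sets and normalize $U$ at $(y,s)$.
Since $\Sm_s(\eta)\subset O$, the point $(y,s)$ and the scale $r$ have the required properties.
\end{proof}

\subsection{Choice of the basepoint}
Next we find a point and a scale at which Proposition~\ref{Prop_gain} applies.
We will use the following form of Gromov's theorem on groups of polynomial growth \cite[Section~8]{Gro}.
For all $p',D$ there are $L,C$ such that a group with a symmetric generating set $S\ni1$ satisfying $\#S^l\leq p'l^D$ for $l=1,\ldots,L$ has a nilpotent subgroup of index at most $C$.

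\begin{Proposition}\label{Prop_base}
Let $T\geq100$, $q\in(0,1)$ and $\theta:=q/144$.
For all $\eps>0$ and $p\geq1$ there are $\eps_0>0$ and $C_0<\infty$ with the following property.
If $\Gamma\neq\{1\}$ is $(k,\eps_0)$-split, then after a time shift and a parabolic rescaling there is a pointed setting in which $S$ generates $\Gamma$, some $\Gamma$-invariant heat flow satisfies (\ref{eq_split}), and
\begin{equation}\label{eq_final}
\int_{-T}^{-1}\nu_s(Z_s(\theta))\,ds\leq qT.
\end{equation}
Unless $\Gamma$ has a nilpotent subgroup of index at most $C_0$, we can also arrange that $\#S\geq p$.
\end{Proposition}

\begin{proof}
Let $(y_0,t_0)$ and $r_0$ be as in the definition of a split group, and let $t_-:=t_0-r_0^2/\eps_0$.
By a \emph{state} we mean a tuple $(y,t,r,u)$ such that $S(y,t,r):=\{\gamma:|\gamma|(y,t)\leq r\}$ generates $\Gamma$ and $u$ is a $\Gamma$-invariant, $\IR^k$-valued heat flow on $[t_-,t]$ with $\GG(y,t)=I$.
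Its \emph{size} is $\#S(y,t,r)$ and its \emph{error} is
\[ E(y,t,r,u):=\int_{t_-}^t\Big(1+\frac{t-s}{Tr^2}\Big)^{-2}\int\big(-\square|\nabla u|^2\big)\,d\nu_{y,t;s}\,ds. \]
The initial state has error at most $\eps_0$, and every state satisfies $P_{t,t-Tr^2}|\nabla u|^2(y)\leq k+4E$.
Call a state \emph{final} if (\ref{eq_final}) holds after we rescale to $r=1$ and take $(y,t)$ as the basepoint.

\begin{Claim}\label{Cl_down}
There is a $K_0(T,q)$ such that if $(y,t,r,u)$ is not final and its error $E$ is sufficiently small, then there is a state $(y',t',\theta r,u')$ with $t'\in[t-Tr^2,t]$ whose error is at most $\theta E$ and whose size is at least $\#S(y,t,r)/K_0$.
\end{Claim}

\begin{proof}
Assume that $r=1$ and $t=0$.
Choose $t'$ uniformly in $[-T,-1]$ and $y'$ according to $\nu_{y,0;t'}$.
Then $y'\in Z_{t'}(\theta)$ with probability at least $q$.
For every $s<0$, the average over $t'$ of
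\[ \chi_{\{t'\geq s\}}\Big(1+\frac{t'-s}{T\theta^2}\Big)^{-2} \]
is at most $2\theta^2$, and it is at most $4\theta^4T^2/s^2$ if $|s|\geq2T$.
In both cases it is at most $18\theta^2(1+|s|/T)^{-2}$.
So the average of $E(y',t',\theta,u)$ is at most $18\theta^2E$.

Hence each of the following conditions fails with probability at most $q/4$:
\[ E(y',t',\theta,u)\leq\frac{72\theta^2}{q}E=\frac\theta2E,\qquad\GG(y',t')\geq\tfrac12I,\qquad\#S(y',t',\theta)\geq\frac{\#S(y,0,1)}{K_0}. \]
For the second one use Lemma~\ref{Lem_Gram}.
For the third one apply Lemma~\ref{Lem_packing} to $S(y,0,1)$ and take the largest class.
Choose $y'\in Z_{t'}(\theta)$ such that all three conditions hold, and normalize $u$ at $(y',t')$.
\end{proof}

By (\ref{eq_discrete}), the scales of all states are bounded from below.
So repeated use of Claim~\ref{Cl_down} leads to a final state, after moving back in time by at most $2Tr_0^2$.
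This proves the first statement.

For the second statement let $p':=pK_0^2$ and $D:=\lceil4\log K_0\rceil$, and let $L,C_0$ be given by Gromov's theorem.
Suppose that $\Gamma$ has no nilpotent subgroup of index at most $C_0$.
Then for every state $(y,t,r,u)$ with error $E$ there is an $l\leq L$ such that $(y,t,lr,u)$ has size at least $p'l^D$.
The error of this new state is at most $l^4E$.
Let $j$ be the least integer with $\theta^j\leq l^{-4}/2$, and note that $K_0^j\leq K_0^2l^D$.
Now apply Claim~\ref{Cl_down} up to $j$ times.
Either we meet a final state of size at least $p$, or we arrive at a state of scale at most $r/2$ and error at most $E$.
In the latter case we repeat the procedure.
By (\ref{eq_discrete}) this ends after finitely many rounds.

All states that occur have scale at most $Lr_0$, error at most $L^4\eps_0$ and time at least $t_0-3TL^2r_0^2$.
So for small $\eps_0$ all steps are legitimate, and the last state has the required properties.
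\end{proof}

\section{Proof of the main theorem}\label{sec_proof}
\subsection{Subgroups generated by powers}
For a group $O$ let $O^{(m)}$ be the subgroup generated by all $m$-th powers.
This construction is compatible with inclusions and with quotients.

\begin{Lemma}\label{Lem_algebra}
For every integer $d$ there are integers $m,f,l$ with the following property.
Let $O$ be a group with a finite symmetric generating set $X\ni1$.
Suppose that $O$ has a nilpotent subgroup of index at most $d$, and that every subgroup generated by a subset of $X^l$ can be generated by $d$ elements.
Then $N:=O^{(m)}$ is nilpotent, and its index and its Hirsch length are at most $f$.
Moreover, for each prime $p$ the set $\Omega:=\{\gamma\in N:\gamma^p=1\}$ either has at most $f$ elements or is a subgroup of order at most $p^f$; which of the two statements is asserted depends only on $p$ and $d$.
\end{Lemma}

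\begin{proof}
A subgroup of index at most $i$ is generated by a subset of $X^{2i}$.
So for large $l$, all subgroups of bounded index that appear below can be generated by $d$ elements.
Let $F\subset O$ be a nilpotent normal subgroup whose index divides $d!$, with lower central series $F=F_1\supset F_2\supset\ldots$.

Let $a:=d+1$.
The abelian group $F_a/F_{2a}$ is generated by commutators of weight less than $2a$ in the generators of $F$.
These are words of bounded length, so $F_a/F_{2a}$ can be generated by $d$ elements.
Therefore one of the $d+1$ factors $F_i/F_{i+1}$, $a\leq i<2a$, is finite, and then so are all later factors.
In the same way, the exponent $p$ group $F/F^{(p)}$ has class less than $2a$.
So there is an $f_0(d)$ such that $F$ has Hirsch length at most $f_0$ and $[F:F^{(p)}]\leq p^{f_0}$ for all $p$.

Since $F$ is residually finite and nilpotent, its $p$-torsion subgroup embeds into a quotient $P$ of $F$ that is a finite $p$-group.
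If $p>f_0$, then $[P:P^{(p)}]<p^p$, so $P$ is regular by a theorem of P.~Hall.
In a regular $p$-group, the solutions of $\gamma^p=1$ form a subgroup of order $[P:P^{(p)}]$; see \cite[III.10]{Hup} for both facts.

Suppose that $p\leq f_0$.
Let $W'\subset P$ be the intersection of the kernels of all homomorphisms to the group of unitriangular $d\times d$ matrices over $\mathbb F_p$.
Set $W:=W'$ if $p$ is odd and $W:=(W')^{(2)}$ if $p=2$.
The index of $W$ is at most some $i_0(d)$, so $W$ can be generated by $d$ elements.
This implies that $W$ is powerful \cite[Proposition~2.12]{DDMS}.
In a powerful $p$-group, the number of solutions of $\gamma^p=1$ equals $[W:W^{(p)}]$ by \cite{FA}, and this index is at most $p^d$.

Let $m:=d!\,i_0!$.
Then $N\subset F$, and $N$ maps into $W$ if $p\leq f_0$.
This proves all assertions except the index bound.
The group $O/N$ is finite, has $d$ generators and has exponent dividing $m$.
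So its order is bounded, by the solution of the restricted Burnside problem \cite{Zel}.
\end{proof}

\subsection{The induction}
Theorem~\ref{Thm_main} is the case $k=0$ of the following theorem, applied to the universal cover.

\begin{Theorem}\label{Thm_induction}
For $k=0,\ldots,n+1$ there are $\eps_k>0$ and $C_k<\infty$, depending only on $n$, such that every $(k,\eps_k)$-split group can be generated by $C_k$ elements and has a nilpotent subgroup of index at most $C_k$.
\end{Theorem}

\begin{proof}
There is nothing to prove for $k=n+1$.
Suppose that the theorem holds for $k+1$.
We choose constants in the following order.
\begin{enumerate}[label=\arabic*.]
\item Let $m,f,l$ be given by Lemma~\ref{Lem_algebra} for $d=C_{k+1}$.
\item Let $K,T,\rho(\cdot)$ be given by Proposition~\ref{Prop_descent}, with $f$ as the number of cosets.
\item Let $q:=\eps_*/100$, $\theta:=q/144$ and $\eps':=\min\{\eps_{k+1},q\}$.
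Let $\sigma,\eps,\overline\eta$ be given by Proposition~\ref{Prop_gain}.
\item Choose $\eta_1<\ldots<\eta_{3f+20}=\overline\eta$, starting from the largest.
Each $\eta_j$ is so small that Lemma~\ref{Lem_small} holds for $(\eta,\eta')=(\eta_j,\eta_{j+1}/2)$, that $\eta_j\leq\rho(\eta_{j+1})$, and that $\max\{l,m,2f4^f\}\,\eta_j\leq\eta_{j+1}$.
\item Let $K_1$ be the constant from Lemma~\ref{Lem_packing} for $R=1$ and precision $\eta_1/\sqrt T$.
\item Let $\eps_k$ and $C_0$ be given by Proposition~\ref{Prop_base} for $T,q,\eps$ and size $(f+1)K_1$.
\end{enumerate}

Let $\Gamma\neq\{1\}$ be $(k,\eps_k)$-split, and consider a pointed setting as in Proposition~\ref{Prop_base}.
Let $J\subset[-T,-1]$ be the set of times $s$ such that every subgroup generated by a subset of $\Sm_s(\overline\eta)$ is $(k+1,\eps_{k+1})$-split.
This set is measurable, since it is determined by the finite sets $\Sm_s(\overline\eta)$.
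By (\ref{eq_final}), Proposition~\ref{Prop_gain} applies to all $s'\in[-T,-2]$ outside a set of measure $2qT$.
Averaging over $s'$, we get
\[ \big|[-T,0]\setminus J\big|\leq3+2qT+2\eps'T\leq\eps_*T/4. \]
Fix $s_0\in J$ with $s_0\geq-\eps_*T/2$ and let $J_0:=J\cap[-T,s_0]$.
Then $|J_0|\geq(1-\eps_*)T$.
For $s\in J_0$ and $j<3f+20$ set
\[ O_s(j):=\langle\Sm_s(\eta_j)\rangle,\qquad N_s(j):=O_s(j)^{(m)}. \]
By the induction hypothesis, Lemma~\ref{Lem_algebra} applies to $O_s(j)$ and to all its quotients.
By Lemma~\ref{Lem_small}\ref{small_c},
\begin{equation}\label{eq_chain}
\gamma N_s(j)\gamma^{-1}\subset N_s(j+1)\qquad\text{for all }\gamma\in S^K\cup\Sm_t(\eta_j),\quad t\in[s,-1].
\end{equation}

By Lemma~\ref{Lem_packing}, the set $S$ is covered by $K_1$ left translates of $\Sm_{s_0}(\eta_1)$.
Hence $\Gamma$ can be generated by $K_1+C_{k+1}$ elements, which is the first assertion of the theorem.

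If $\Gamma$ has no nilpotent subgroup of index at most $C_0$, then we choose the pointed setting such that $\#S\geq(f+1)K_1$.
In this case $O_{s_0}(1)$ has more than $f$ elements, so
\begin{equation}\label{eq_nontrivial}
N_{s_0}(1)\neq\{1\}.
\end{equation}

\begin{Claim}\label{Cl_torsion}
Let $s\in J_0$ and $j\leq2f+18$.
If $N_s(j)$ has an element of prime order $p$, then $N_s(j+f)$ contains a non-trivial finite $p$-group that is normal in $\Gamma$.
The same is true for the images of these groups in any quotient of $\Gamma$.
\end{Claim}

\begin{proof}
The sets $\Omega_i:=\{\gamma\in N_s(i):\gamma^p=1\}$, $j\leq i\leq j+f$, are non-trivial and increase with $i$.
By Lemma~\ref{Lem_algebra} we have $\Omega_i=\Omega_{i+1}$ for some $i$.
By (\ref{eq_chain}), this set is invariant under conjugation by $S$, and hence by $\Gamma$.
It generates a finite $p$-group, because $N_s(i)$ is nilpotent.
The proof in a quotient is the same.
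\end{proof}

\begin{Claim}\label{Cl_ICC}
Some element of $\Gamma\setminus\{1\}$ has only finitely many conjugates.
\end{Claim}

\begin{proof}
Suppose not.
Then $\Gamma$ is not virtually nilpotent, so (\ref{eq_nontrivial}) holds.
By Claim~\ref{Cl_torsion}, the groups $N_s(j)$ are torsion-free for $s\in J_0$ and $j\leq2f+18$.
Recall that roots are unique in a torsion-free nilpotent group.
In particular, the center of a subgroup of finite index is its intersection with the center of the whole group.

Choose $j\leq f$ such that $N:=N_{s_0}(j)$ and $N_{s_0}(j+1)$ have the same Hirsch length.
For $\gamma\in S$, both $N$ and $\gamma N\gamma^{-1}$ have finite index in $N_{s_0}(j+1)$.
So the center $A_0$ of $N$ is commensurable with all its conjugates in $\Gamma$.
Call an element of $\Gamma$ a \emph{root} if it has a positive power in $A_0$.
Then conjugates of roots are roots.

The group $N$ is generated by a subset of $\Sm_{s_0}(2f\eta_j)$, and its class is at most $f$.
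A non-trivial commutator of maximal weight in these generators is an element $b_0\in A_0\cap\Sm_{s_0}(\eta_{j+1})$ of infinite order.

For $j+1\leq i\leq j+6$ let $R_s(i)$ be the set of roots in $N_s(i)\cap\Sm_s(\eta_i)$, and let
\[ A(i):=\big\langle R_s(i)\;:\;s\in J_0\big\rangle. \]
We show that $A(i)$ is abelian.
Suppose that $c\in R_s(i)$, that $t\geq s$, and that $\gamma\in\Sm_t(\eta_i)$ commutes with $A_0$.
Then $c$ and $\gamma c\gamma^{-1}$ have the same $e$-th power for some $e\geq1$.
Both lie in $N_s(i+1)$ by (\ref{eq_chain}), so they are equal.
Applying this to the generators of $N$ shows that every $R_s(i)$ commutes with $N$, and hence with $A_0$.
We may therefore apply it again to $\gamma\in R_t(i)$, which proves that $A(i)$ is abelian.
It follows that $A(i)$ consists of roots.

We now verify Condition~\ref{desc_ii} of Proposition~\ref{Prop_descent} for $A:=A(j+5)$, $\eta:=\eta_{j+4}$ and the set $J_0$.
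Let $s\in J_0$.
By Lemma~\ref{Lem_small}\ref{small_d}, a positive power of $b_0$ lies in $\Sm_s(\eta_{j+2})$.
Its $m$-th power is a non-trivial element of $R_s(j+3)\subset A\cap\Sm_s(\rho(\eta))$.

Next let $b\in A\cap\Sm_s(\eta)$ and $\gamma\in S^K$.
Since $\gamma R_t(j+5)\gamma^{-1}\subset R_t(j+6)$ for all $t\in J_0$, we have
\[ \gamma b\gamma^{-1}\in A(j+6)\cap\Sm_s(\eta_{j+5}/2). \]
These conjugates lie in $O_s(j+5)$, so they meet at most $f$ cosets of $N_s(j+5)$.
If two of them, say $b'$ and $b''$, lie in the same coset, then $(b')^{-1}b''$ is a root in $N_s(j+5)\cap\Sm_s(\eta_{j+5})$ and thus belongs to $A$.
So the conjugates meet at most $f$ left cosets of $A$.

Proposition~\ref{Prop_descent} now gives a non-trivial element with at most $K$ conjugates, which is a contradiction.
\end{proof}

\begin{Claim}\label{Cl_primitive}
Suppose that $\Gamma$ is finite and has a maximal subgroup with trivial normal core.
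Then $\Gamma$ has an abelian subgroup of index at most $C':=\max\{C_0!,K!\}$.
\end{Claim}

\begin{proof}
Let $E$ be the largest nilpotent normal subgroup of $\Gamma$.
In such a group, $E$ is either trivial, or an abelian minimal normal subgroup that equals its own centralizer \cite[A.15]{DH}.
So we are done if $\Gamma$ has a nilpotent subgroup of index at most $C_0$.

Otherwise (\ref{eq_nontrivial}) holds.
By Claim~\ref{Cl_torsion}, the group $N:=N_{s_0}(f+1)$ contains a non-trivial normal $p$-subgroup of $\Gamma$, which must be $E$.
Since $N$ is nilpotent and $E$ is its own centralizer, $N$ is a $p$-group.
If $N\neq E$, then Claim~\ref{Cl_torsion} would give a non-trivial normal $p$-subgroup of $\Gamma/E$, contradicting the maximality of $E$.
So $E=N$, and $E$ is generated by elements of $\Sm_{s_0}(\frac14)$.

By Proposition~\ref{Prop_descent}\ref{desc_i}, the group $E$ contains a non-trivial conjugacy class of $\Gamma$ with at most $K$ elements.
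This class generates $E$.
So $\Gamma$ acts on it with kernel $E$, and $[\Gamma:E]\leq K!$.
\end{proof}

Claims~\ref{Cl_ICC} and \ref{Cl_primitive} hold for all non-trivial $(k,\eps_k)$-split groups, and therefore for all non-trivial quotients of $\Gamma$.
By Claim~\ref{Cl_ICC} and the theorem of Duguid and McLain \cite{DM,McL}, the group $\Gamma$ is virtually nilpotent.

It remains to bound the index.
Let $\Gamma^*$ be the intersection of all subgroups of $\Gamma$ of index at most $C'$.
Since $\Gamma$ has boundedly many generators, $[\Gamma:\Gamma^*]$ is bounded in terms of $n$.
Let $Q$ be a finite quotient of $\Gamma$ and let $Q^*$ be the image of $\Gamma^*$.
By Claim~\ref{Cl_primitive}, the commutator subgroup of $Q^*$ lies in the normal core of every maximal subgroup of $Q$, and hence in the Frattini subgroup of $Q$.
By Gasch\"utz' theorem, a normal subgroup that is nilpotent modulo the Frattini subgroup is nilpotent \cite[5.2.15]{Rob}.
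So $Q^*$ is nilpotent.

Thus all finite quotients of $\Gamma^*$ are nilpotent.
As $\Gamma^*$ is finitely generated and virtually nilpotent, it is polycyclic.
By Hirsch's theorem, a polycyclic group whose finite quotients are all nilpotent is nilpotent \cite[5.4.18]{Rob}.
This completes the induction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor_global}]
The group $\pi_1(M,x)$ is generated by loops of length at most $2\diam(M,g_t)$.
So Assertion~(a) follows from Theorem~\ref{Thm_main}, and Assertion~(b) follows from Assertion~(a) after a time shift.

Suppose that Assertion~(c) fails at time $t$.
Then for every point $y$ of the universal cover, the group $\Gamma_y$ generated by $\{\gamma:|\gamma|(y,t)<\eps(n)\sqrt t\}$ is non-trivial and virtually nilpotent.
In a torsion-free hyperbolic group, such a subgroup is cyclic and lies in a unique maximal cyclic subgroup.
Since $\Gamma_y\subset\Gamma_{y'}$ for all $y'$ near $y$, this maximal cyclic subgroup is independent of $y$.
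It is therefore normal, which is impossible in a non-elementary hyperbolic group.
\end{proof}

\end{document}
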